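\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{The Birkhoff normal form determines\\ a generic analytic billiard table}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At an elliptic billiard orbit of period two, the Birkhoff normal form fixes only one in four Taylor coefficients of the two mirrors. The others are free at the level of formal series, and so the normal form has been used to recover a table only under two symmetry assumptions.

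We show that this freedom disappears once the series are required to converge. For every Diophantine rotation number, a generic real-analytic table is determined up to congruence by the length and the normal form of this one orbit, among all analytic tables and with no symmetry assumed. The same is true for almost every table, and within the centrally symmetric class. In that class, with the normal form of a generic table prescribed, every wrong choice of the odd derivatives makes the even series diverge.

The proof recovers from the formal normal form the sizes of the nearby resonances, and shows by counting that these overdetermine the table.
\end{abstract}

\section{Introduction}

Consider a billiard ball bouncing between two mirrors along their common normal. If this orbit is elliptic and non-resonant, an area-preserving formal change of variables brings the return map to its Birkhoff normal form. This is the map that turns the circle of area $2\pi J$ by the angle $2\theta(J)$, where
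\[
\theta(J)=\theta_0+\theta_1J+\theta_2J^2+\dots,\qquad 0<\theta_0<\pi .
\]
The series can be read from the lengths of nearby periodic orbits \cite{cdv,siburg}, so it is natural to ask how much it says about the mirrors.

Colin de Verdi\`ere \cite{cdv} showed that it determines an analytic table with two axes of symmetry. Without symmetry, a count of coefficients seems to close the subject. In two consecutive orders the mirrors have four Taylor coefficients, and the normal form has one. One can prescribe three of the four and adjust the last to obtain any normal form. The classical normal form has therefore been regarded as insufficient, see \cite{zres}. The results for tables with one symmetry \cite{z,hz} use wave invariants instead.

This count is formal, and the adjusted series may diverge. Koval \cite{koval} studied the issue for centrally symmetric tables, extending a problem of Treschev \cite{tresh,wz}. He prescribed a convergent odd part of the table and a convergent normal form, and proved that for almost every such pair the even part diverges factorially. He also suggested that divergence might single out the true odd derivatives in inverse problems. To achieve this, one has to treat the normal form of a given table rather than a typical series, and one has to exclude \emph{every} other odd part. So the question is the following.

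\begin{question}
Given an analytic table with an elliptic orbit of period two, is there a different analytic table with an orbit of the same length and the same normal form?
\end{question}

We prove that typically there is none.

\subsection{Main results}

Fix $\theta_0$ with $\theta_0/\pi$ Diophantine, and scale the distance between the mirrors to $1$. A \emph{table} $q$ is a pair of real-analytic germs of curves
\[
x\mapsto(c_0x,\,q_0(x)),\qquad x\mapsto(c_1x,\,1-q_1(x)),
\]
where $c_0=c>0$, $c_1=1/c$ and
\[
q_\sigma(x)=\tfrac12(c_\sigma^2-\cos\theta_0)x^2+\sum_{j\ge3}q_{\sigma,j}x^j,\qquad \sigma\in\Z/2 .
\]
Every pair of analytic mirrors with an elliptic orbit of this length and rotation angle has this form. Indeed, ellipticity means that the curvatures satisfy $0<(1-k_0)(1-k_1)<1$, and then $1-k_\sigma=c_\sigma^{-2}\cos\theta_0$ defines $c$ and $\theta_0$.

Two tables are \emph{congruent} if they differ by the reflection $x\mapsto-x$, by the exchange of the mirrors, or by both. A \emph{partner} of $q$ is any table with the same normal form. We do not ask a partner to be close to $q$, and its radius of convergence may be arbitrarily small. We call $q$ \emph{determined} if all its partners are congruent to it.

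\begin{theorem}\label{th1}
Let $R>0$.
\begin{enumerate}
\item Consider the tables with $\sum|q_{\sigma,j}|R^j<\infty$, with the topology given by this norm and by $c$. A residual set of them is determined.
\item Let $q^*$ be any table. Choose $c$ uniformly in an interval, and choose the numbers $q_{\sigma,j}-q^*_{\sigma,j}$ uniformly in $[-R^{-j},R^{-j}]$, all independently. Then $q$ is determined almost surely.
\end{enumerate}
\end{theorem}

A table is \emph{centrally symmetric} if $c=1$ and $q_1(x)=q_0(-x)$. This is the period two case of the setting of \cite{koval}.

\begin{theorem}\label{th2}
Both parts of Theorem \ref{th1} hold in the class of centrally symmetric tables, with partners taken in that class. Thus, if one prescribes the normal form of a generic table of the class, the formal even part diverges for every convergent odd part other than the true one and its negative.
\end{theorem}

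The result also applies to closed tables.

\begin{corollary}\label{cor}
Consider the convex domains of positive curvature whose support function is bounded and holomorphic in a fixed strip, with the supremum norm. Require the segment from $(0,0)$ to $(0,1)$ to be an elliptic orbit with angle $2\theta_0$. A generic such domain is determined by the length and the normal form of this orbit, up to isometry, among all domains with connected analytic boundary.
\end{corollary}

All three statements follow from a description of the exceptional set. Let $j^Kq$ be the vector formed by $c$ and the $q_{\sigma,j}$ with $j\le K$. It lies in $\R^{2K-3}$, or in $\R^{K-2}$ for the symmetric class. We call a set $\mathcal A$ of tables \emph{thin} if it is closed under coefficientwise convergence and, for every $C$, the volume of $j^K\mathcal A$ is at most $e^{-CK^2}$ for all large $K$.

\begin{theorem}\label{th3}
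In either class, the tables that are not determined lie in a countable union of thin sets.
\end{theorem}

\subsubsection{Resonances hidden in the normal form}

If $\theta_1\neq0$, the orbit is surrounded by resonances $\theta=\pi p/k$. The size of each is measured by a Poincar\'e--Melnikov coefficient $m_{k,p}$. The averaged length of the invariant curves, as a function of $\theta$, has a double pole at $\pi p/k$ with coefficient proportional to $m_{k,p}^2$. The normal form gives only the Taylor series of this function at $\theta_0$. We show that the series nevertheless determines each $m_{k,p}$ up to sign, with a superexponentially small error.

Each order $k$ contributes two Taylor coefficients but many resonances $p/k$. So the count of data against unknowns is reversed.

\subsubsection{Relation to other inverse problems}

The rigidity theorem of \cite{dkw} and the determination theorem of \cite{dkl} use the lengths of periodic orbits and assume symmetry. Closer to our setting, Helfter \cite{helfter} considers generic even potentials of the standard map. He excludes deformations with finite Fourier support that preserve the jet of Mather's function at an algebraic Diophantine number. In Theorem \ref{th1} all coefficients are unknown, and the competitor need not be a deformation.

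P\'erez-Marco \cite{perez} and Krikorian \cite{krik} proved that normal forms of analytic area-preserving maps generically diverge. Krikorian's work also shows that this formal object carries information on the size of resonances. Complex rotation numbers and quasi-analyticity were developed in \cite{ms,cms} and applied to billiards in \cite{fkt}. Proposition \ref{quasi} is a tool of this kind, and we prove it from scratch.

Section \ref{sec2} adapts the Lagrangian KAM scheme of Levi and Moser \cite{lm}, with the Bruno--R\"ussmann choice of radii \cite{russ}. The counting in Section \ref{sec6} is an entropy argument in the tradition of \cite{kt}.

\subsubsection{Comments on the assumptions}

We do not prove that every table is determined. The proof needs resonances near the orbit, so it says nothing about hyperbolic orbits or about the case $\theta_1=0$, which includes Treschev's problem. Period two is used through time reversal, which leaves only a sign undetermined in $m_{k,p}$ rather than a phase.

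\subsection{Plan of the proof}

In Section \ref{sec2} we construct and estimate formal invariant curves. In Section \ref{sec3} we show that partners have the same coefficients $m_{k,p}$ up to sign. In Section \ref{sec4} we compute the response of $m_{k,p}$ to a high-order change of the table. It is governed by two \emph{slope functions} $y_0,y_1$.

Section \ref{sec5} gives a lower bound for this response. In Section \ref{sec6} we deduce that, outside thin sets, the slopes of partners have equally distributed real parts on small circles. In Section \ref{sec7} we recover the table from this.

\section{Main equation and its formal solution}\label{sec2}

\subsection{The equation}

Put $g=\cos\theta_0\ne0$, and fix $\varsigma$ with $\dist(j\theta_0,\pi\Z)\ge(2j)^{-\varsigma}$ for all $j\geq1$. The length of a chord is
\begin{align*}
L_\sigma(x,x')&=\big((c_\sigma x-c_{\sigma+1}x')^2+(1-q_\sigma(x)-q_{\sigma+1}(x'))^2\big)^{1/2}\\
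&=1+\tfrac g2(x^2+x'^2)-xx'+\dots
\end{align*}
Let $\mathcal R$ be the ring of pairs $f=(f_0,f_1)$ of formal power series in $z,w$. Put $I=zw$ and $f^\pm=(f_0\pm f_1)/2$. We write $O_d$ for a series with no terms of total degree below $d$; negative powers of $I$ are allowed. For complex $\theta$ set
\[
(Tf)_\sigma(z,w)=f_{\sigma+1}(e^{i\theta}z,e^{-i\theta}w),\qquad \nabla=1-T^{-1},
\]
\[
D=z\partial_z-w\partial_w,\qquad \mathcal E=z\partial_z+w\partial_w .
\]
The monomial $(\pm1)^\sigma z^aw^b$ has \emph{harmonic} $a-b$, and $T$ multiplies it by $\pm e^{i(a-b)\theta}$. The mean $\av f$ is the part of $f^+$ with harmonic $0$. We call $f$ \emph{symmetric} if $f(z,w)=f(w,z)$.

We look for a symmetric $\varphi\in\mathcal R$ and a scalar series $\mu(I)$ with
\begin{equation}\label{main}
E(\varphi):=\partial_1L(\varphi,T\varphi)+\partial_1L(\varphi,T^{-1}\varphi)+\mu\varphi=0 .
\end{equation}
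Where $\mu$ vanishes, this is the law of reflection. If $G(\varphi)=L(\varphi,T\varphi)+\frac12\mu\varphi^2$, then
\begin{equation}\label{var}
dG(\varphi)\psi=E(\varphi)\psi+\nabla\big(\partial_2L(\varphi,T\varphi)\,T\psi\big).
\end{equation}

Take $\mu(0)=2\cos\theta-2g$. The linear part of \eqref{main} multiplies harmonic $j$ of $f^\pm$ by
\[
\Delta_j^\pm=2\cos\theta\mp2\cos j\theta .
\]
For $\theta\notin\pi\mathbb Q$, only $\Delta^+_{1}=\Delta^+_{-1}$ vanishes. Solving degree by degree, we get a unique symmetric solution $\hat\varphi=z+w+O_2$ with no further terms of harmonic $\pm1$ in $\hat\varphi^+$, together with a unique
\[
\hat\mu=2\cos\theta-2g+\sum_{j\ge1}\mu_j(\theta)I^j .
\]
The coefficients are rational in $e^{i\theta}$ and polynomial in $c^{\pm2}$ and the $q_{\sigma,j}$. Solving $\hat\mu=0$ for $\theta$ as a series in $I$ gives the Birkhoff conjugacy.

Assume that the \emph{twist} $\kappa=\mu_1(\theta_0)$ is not zero. For $\theta$ near $\theta_0$ we multiply $z$ and $w$ by a common series in $I$ and obtain a solution of \eqref{main} with
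\[
\mu=2\cos\theta-2g+\kappa I,\qquad \varphi=A(z+w)+O_2,\qquad A=(\kappa/\mu_1(\theta))^{1/2}.
\]
The part of $\varphi$ of degree $d$ involves only $\hat\varphi$ up to degree $d+1$ and the jet $j^{d+3}q$. It is meromorphic near $\theta_0$, with poles only at points $\pi p/k$ with $k\le d+2$. The counterterm $\mu$ vanishes at
\[
I_\theta=2(g-\cos\theta)/\kappa .
\]

Write $\av{G(\varphi)}=\sum_jS_j(\theta)I^j$, and let $\beta(\theta)=\sum_jS_j(\theta)I_\theta^j$, viewed as a formal series in $\theta-\theta_0$. By \eqref{var},
\[
\beta'(\theta)=i\av{\partial_2L(\varphi,T\varphi)\,DT\varphi}\big|_{I=I_\theta}=2I_\theta\sin\theta_0+\dots
\]
This is the area enclosed by the formal invariant curve, divided by $2\pi$. So $\beta'$ is the inverse series of $\theta(J)$, and $\kappa=4\theta_1\sin^2\theta_0$. Since $\beta(\theta_0)=1$, \emph{partners have the same $\kappa$, $I_\theta$ and $\beta$.}

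\subsection{The linearized equation}

Let $\phi$ be the truncation of $\varphi$ at degree $d\ge6$. Put $\psi=\varphi-\phi$, $E=E(\phi)$, $u=D\phi$, $v=\mathcal E\phi$, and
\[
W(f,f')=\partial_1\partial_2L(\phi,T\phi)\,(f\,Tf'-f'\,Tf),\quad W=W(u,v),\quad \mathcal T=\frac{2\kappa I\phi v}{W\,T^{-1}W}.
\]
The series $W/I$ is a unit of $\mathcal R$ with constant term $4iA^2\sin\theta$. Hence
\[
\mathcal T\in I^{-1}\mathcal R,\qquad \av{\mathcal T}=-\kappa/(4A^2\sin^2\theta)+O(I).
\]

\begin{lemma}\label{lin}
Let $P=W(u,\psi)$ and $X=W(\psi,v)/W$. Then
\begin{gather}
\psi=Xu+Pv/W,\qquad T\psi=X\,Tu+P\,Tv/W,\qquad \av{u\psi}=0,\label{l1}\\
\nabla P=-uE+O_{2d},\qquad \nabla X=vE/T^{-1}W-\mathcal TP+O_{2d}.\label{l2}
\end{gather}
\end{lemma}

\begin{proof}
The first two identities are Cramer's rule. The third holds because $u\psi$ changes sign when $z$ and $w$ are exchanged.

Let $\mathcal L$ be the derivative of \eqref{main} at $\phi$. Then $\nabla W(f,f')=f\mathcal Lf'-f'\mathcal Lf$. Applying this to $P$, $XW$ and $W$ gives
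\[
\nabla P=u\mathcal L\psi-\psi\mathcal Lu,\qquad
\nabla X=-\frac v{T^{-1}W}\Big(\mathcal L\psi-\frac PW\mathcal Lv-X\mathcal Lu\Big).
\]
Now substitute $\mathcal L\psi=-E+O_{2d+2}$, $\mathcal Lu=DE$ and $\mathcal Lv=\mathcal EE-2\kappa I\phi$. The remainders are as stated, since $E$ and $\psi$ are $O_{d+1}$, while $X$ and $P/W$ are $O_d$.
\end{proof}

\subsection{Bounds}

Let $\K_M$ be the set of tables with $M^{-1}\le c\le M$, $|q_{\sigma,j}|\le M^j$ and $|\kappa|\ge M^{-1}$. It is compact under coefficientwise convergence. Constants $C$ are uniform on $\K_M$. The bounds below also hold for complex coefficients whose moduli satisfy these inequalities with $2M$ in place of $M$. Put
\[
\Omega_n(\theta)=\min_{1\le j\le n}\min\{1,\dist(j\theta,\pi\Z)\},\qquad
\mathcal B_n(\theta)=\sum_{j\le3n}j^{-2}\log\frac1{\Omega_j(\theta)} .
\]

\begin{lemma}\label{kam}
There is $r_0>0$ such that for $|\theta-\theta_0|\le r_0$ the coefficients of degree $n$ of $\varphi$ and $T\varphi$ are at most $(Ce^{C\mathcal B_n(\theta)})^n$.
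\end{lemma}

\begin{proof}
Let $\|f\|_r=\max_\sigma\sum|f_{\sigma,ab}|r^{a+b}$. For symmetric $f$ we have $\|T^{-1}f\|_r=\|Tf\|_r$. Let $\phi_1=A(z+w)$. We keep the inductive hypothesis
\begin{equation}\label{ind}
\|\mathcal E(\phi-\phi_1)\|_s+\|\mathcal ET(\phi-\phi_1)\|_s\le\eps_0s,
\end{equation}
where $\eps_0$ is a small constant and $s\le\eps_0$. For $d=6$ it holds with $\eps_0/2$ and a uniform $s$, if $r_0$ is small.

Under \eqref{ind}, the series $I/W$, $I/T^{-1}W$, $\mathcal T$, $1/\av{\mathcal T}$ and $I/\av{u^2}$ are bounded by $C$ at every radius $r\le s$. Also $\|E\|_r\le Cr(r/s)^d$.

Below degree $2d$, only harmonics of size at most $2d+1$ occur in \eqref{l2}. On such series with zero mean, $\nabla^{-1}$ has norm at most $C/\Omega$, where $\Omega=\Omega_{2d+1}$. We now find four quantities in turn:
\begin{itemize}
\item $P-\av P$ from the first equation of \eqref{l2};
\item $\av P$ from the mean of the second equation;
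\item $X-\av X$ from the second equation;
\item $\av X$ from $\av{u\psi}=0$.
\end{itemize}
By \eqref{l1}, the part $\psi'$ of $\psi$ of degree at most $2d-2$ satisfies
\[
\|\psi'\|_r+\|T\psi'\|_r\le Cr^{-1}\Omega^{-2}(r/s)^d .
\]
Choose $r$ by $r^{d-2}=s^d\Omega^2/(C_1d^2)$, with $C_1$ large. At radius $r$, adding $\psi'$ increases the left side of \eqref{ind} by at most $\eps_0r/d$.

We iterate along $d=6,10,18,\dots$, replacing $d$ by $2d-2$ and $s$ by $r$. Since $\sum1/d<1/2$, the hypothesis persists. At each step
\[
\log\frac1r=\frac d{d-2}\log\frac1s+\frac{\log(C_1d^2\Omega_{2d+1}^{-2})}{d-2}.
\]
The product of the factors $d/(d-2)$ converges. The sum of $d^{-1}\log(1/\Omega_{2d+1})$ over the steps with $d<n$ is at most $9\mathcal B_n$. So degree $n$ is reached with $\log(1/r)\le C+C\mathcal B_n$.
\end{proof}

We call $\theta$ \emph{$n$-good} if $|\theta-\theta_0|\le r_0$ and $\theta$ is at distance at least $|\theta-\theta_0|^5$ from every $\pi p/k$ with $k\le n$. For such $\theta$ and $j\le n$ we have $\Omega_j\ge C^{-1}j^{-5\varsigma-5}$. Indeed, either $j|\theta-\theta_0|\le\frac12(2j)^{-\varsigma}$ and the Diophantine condition applies, or goodness gives the bound. We obtain two facts.

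\begin{itemize}
\item[(A)] At $3n$-good points, the coefficients of degree $n$ of $\varphi$ and $T\varphi$ are at most $C^n$. At $6j$-good points, $|S_j|\le C^j$.
\item[(B)] The function $S_j$ has poles only at reduced fractions $\pi p/k$ with $k\le2j+2$, of order at most $Cj/k$.
\end{itemize}
For (B), note that $\mathcal B_n\le O(1)+\frac2k\log|\theta-\pi p/k|^{-1}$ as $\theta\to\pi p/k$.

\section{Resonant coefficients}\label{sec3}

\subsection{A uniqueness property}

Let $q,\tilde q\in\K_M$ be partners. A tilde marks the objects attached to $\tilde q$. Put
\[
F_n(\theta)=\sum_{j<n}(S_j-\tilde S_j)(\theta)\,I_\theta^j .
\]
We decrease $r_0$ so that, by (A), $F_n$ converges to a bounded holomorphic function $F$ on
\[
\mathcal D=\{|\theta-\theta_0|<r_0,\ |\im\theta|>|\theta-\theta_0|^5\},
\]
with $|F-F_n|\le(C|\theta-\theta_0|)^n$.

\begin{proposition}\label{quasi}
$F$ vanishes on $\mathcal D$.
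\end{proposition}

\begin{proof}
Let $r$ be small and $n=\lfloor\eps/r\rfloor$, with $\eps$ a small constant. Since $\beta=\tilde\beta$, the function $F_n$ vanishes to order at least $n$ at $\theta_0$.

Fractions with denominators at most $Q$ are $Q^{-2}$-separated. Summing over dyadic ranges of denominators and using (B), we see that the poles $a_i$ of $F_n$ in $|\theta-\theta_0|\le9r$ have total multiplicity at most
\[
Cn(1/k_{\min}+rn)\le C\eps n .
\]
Here $k_{\min}$ is the least denominator occurring in this disc, and it tends to infinity as $r\to0$.

The same separation gives a radius in $[8r,9r]$ whose circle about $\theta_0$ is $6n$-good. On this circle $|F_n|\le C$. The maximum principle for $F_n\prod(\theta-a_i)/(\theta-\theta_0)^n$ gives
\[
|F(\theta)|\le C\,4^{-n}\prod_i\frac{18r}{|\theta-a_i|}\qquad\text{for }\theta\in\mathcal D,\ |\theta-\theta_0|\le2r .
\]

Take a fixed disc in $\mathcal D$ tangent to the real axis at $\theta_0$. On the part of its boundary where $r\le|\theta-\theta_0|\le2r$, each function $\log(18r/|\theta-a_i|)$ has average at most $C$. For small $\eps$, the integral of $\log|F|$ over this part is thus at most $-rn\le-\eps/2$. Summing over dyadic $r$, we find that the boundary integral of $\log|F|$ is $-\infty$. Hence $F=0$ on the disc. This works in both components of $\mathcal D$.
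\end{proof}

\subsection{The pole at a resonance}

Let $k$ be large and $p$ coprime to $k$. Put $\theta_*=\pi p/k$, $t=\theta-\theta_*$, $I_*=I_{\theta_*}$, and assume that
\[
\eta:=|\theta_*-\theta_0|\le k^{-2/3}.
\]
The circle $|t|=\eta^4$ is $9k$-good. Let $\phi$ be the truncation of $\varphi$ at degree $d=k-3$. It is holomorphic for $|t|\le\eta^4$. By the maximum principle, the bounds (A) hold for $\phi$ and $T\phi$ in this disc.

At $t=0$, the $T$-invariant monomials with non-zero harmonic of size less than $2k$ are the products of powers of $I$ with
\[
e_+=(-1)^{p\sigma}z^k,\qquad e_-=(-1)^{p\sigma}w^k .
\]
At $t=0$, let $G_k(I)$ be the coefficient of $e_+$ in $G(\phi)$, and let $\Theta(I)=-4\kappa^{-1}\sin^2\theta_0\,\av{\mathcal T}$. Both series converge for $|I|\le C^{-1}$, where $|G_k|\le C^k$ and $|\Theta|\le C$. Also $\Theta(I_*)=1+O(\eta)$. We define the \emph{resonant coefficient}
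\[
m_{k,p}(q)=\Theta(I_*)^{1/2}\,G_k(I_*).
\]
It is a holomorphic function of the table, bounded by $C^k$, on the complex version of $\K_{2M}$.

\begin{proposition}\label{sign}
If $q,\tilde q\in\K_M$ are partners and $k$ is large, then $|m_{k,p}(\tilde q)\mp m_{k,p}(q)|\le k^{-k/8}$ for one of the two signs.
\end{proposition}

\begin{proof}
Expanding the action at $\phi$ and using \eqref{l1}, we get
\[
\av{G(\varphi)}=\av{G(\phi)}+\tfrac12\av{uE\,X}+\tfrac12\av{vE\,P/W}+O_{3d}.
\]
Here $\phi,u,v,E,W$ and $\mathcal T$ are regular at $t=0$. It suffices to know $P$ and $X$ modulo $O_{2d}$, and we work modulo such terms. The mean of $X$ plays no role, as $\av{uE}=0$.

Apply \eqref{var} to $\psi=u$. At $t=0$, the $T$-invariant part of $uE$ with harmonics $\pm k$ is $kG_k(e_+-e_-)$. Since $\nabla e_\pm=(\pm ikt+O(t^2))e_\pm$, the equations \eqref{l2} give
\[
P=-\frac{G_k}{it}(e_++e_-)+O(1),\qquad
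X-\av X=-\frac{\av{\mathcal T}G_k}{kt^2}(e_+-e_-)+O(t^{-1}).
\]
We used here that harmonic $j$ of $\mathcal T$ has degree at least $|j|-2$. So its harmonics $\pm k$ and $\pm2k$, multiplied by $e_\pm$, are $O_{2d}$. In particular $\av P$ has no pole.

It follows that for $j<n:=\lfloor3d/2\rfloor$ the function $t^2S_j$ is regular at $t=0$. Its value there is the coefficient of $I^j$ in $\av{\mathcal T}G_k^2I^k$. Therefore
\[
t^2F_n\big|_{t=0}=-\frac{\kappa I_*^k}{4\sin^2\theta_0}\big(m_{k,p}(q)^2-m_{k,p}(\tilde q)^2\big)+O((C\eta)^n).
\]

On the circle $|t|=\eta^4$ we have $|F_n|\le C$. All but a fraction $O(\eta)$ of this circle lies in $\mathcal D$, where $|F_n|\le(C\eta)^n$ by Proposition \ref{quasi}. By subharmonicity of $\log|t^2F_n|$, the left side above is at most $(C\eta)^{n(1-o(1))}$. Since $|I_*|\ge\eta/C$ and $n/k\to3/2$, the two squares differ by at most $C^k\eta^{0.45k}\le k^{-k/4}$.
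\end{proof}

\section{Dependence on the table}\label{sec4}

\subsection{Slope functions}

Substitute the inverse series of $I_\theta$ for $\theta$ in $\varphi$. This gives a Birkhoff conjugacy $\varphi^B$. Expand it as
\[
\varphi^B_\sigma(z,I/z)=\varphi^0_\sigma(z)+I\varphi^1_\sigma(z)+\dots
\]
and define the \emph{slope functions}
\[
y_\sigma(z)=\frac{\varphi^1_\sigma(z)}{z\,\partial_z\varphi^0_\sigma(z)}=z^{-2}+\alpha_\sigma z^{-1}+\gamma_\sigma+\dots
\]
They have real coefficients. The reflection $x\mapsto-x$ replaces $y_\sigma(z)$ by $y_\sigma(-z)$, and the exchange of the mirrors exchanges $y_0$ and $y_1$. Multiplying $z$ and $w$ by a series $1+O(I)$ adds a common constant to both slopes.

It is useful to describe them through the symmetric series
\[
\xi_\sigma=(\varphi^0_\sigma)^{-1}\circ\varphi^B_\sigma=z+w+\alpha_\sigma I+\gamma_\sigma I(z+w)+O_4 .
\]
Here $\xi_\sigma(z,0)=z$, and the coefficient of $z^{j-2}w$ in $\xi_\sigma$ is the coefficient of $z^{j-4}$ in $y_\sigma$.

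\begin{lemma}\label{tri}
For $j\ge3$ let $u_j^\pm$ be the coefficient of $z^{j-4}$ in $y^\pm$, except that $u_4^+=\kappa$. Then $u_j^\pm-\lambda_j^\pm q_j^\pm$ is a polynomial in $c^{\pm2}$ and the $q_{\sigma,i}$ with $i<j$. The constants $\lambda_j^\pm$ are non-zero and depend only on $\theta_0$.
\end{lemma}

\begin{proof}
The $u_j^\pm$ do not depend on the scaling of $z,w$, so we may use the conjugacy built from $\hat\varphi$, whose coefficients are polynomial. The coefficient $q_j^\pm$ first enters \eqref{main} through the term $-2jq_j^\pm(z+w)^{j-1}$. This gives $\lambda_4^+=24$, and in all other cases
\[
\lambda_j^\pm=2j(j-1)\big(1/\Delta^\pm_{j-3}-1/\Delta^\pm_{j-1}\big)\big|_{\theta=\theta_0}\ne0.\qedhere
\]
\end{proof}

So $c$, $\kappa$ and the slopes determine the table. We call a table \emph{even} if $q_0$ and $q_1$ are even functions. Applying the lemma to a table and its reflection, we see that this happens exactly when $y_0$ and $y_1$ are both even. For an even table $G(\phi)$ has only terms of even degree, so
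\begin{equation}\label{even}
m_{k,p}=0\quad\text{for odd }k.
\end{equation}

The disc $|\theta-\theta_0|\le C^{-1}n^{-\varsigma-1}$ is $3n$-good. By (A) and Cauchy's estimate, the series $\varphi^0_\sigma$ and $z\varphi^1_\sigma$ converge in a uniform disc $|z|\le4\rho_0$ and depend continuously on $q\in\K_M$. We decrease $\rho_0$ when needed. In particular, $\varphi^0_\sigma$ is univalent in this disc.

\subsection{Linear response}

Fix $\rho<\rho_0$ and a small $\eps>0$. Let $K$ be large and put $H=K^{1/10}$. From now on constants may depend on $\rho$ and $\eps$. A \emph{row} is a coprime pair $(k,p)$ with
\[
\eps K\le k\le(1-\eps)K,\qquad |\tau|\le H,\qquad\text{where }\tau=p-k\theta_0/\pi .
\]
A quantity is \emph{negligible} if it is $O(K^{-\eps'K})$ for some $\eps'>0$.

We view pairs of functions on $|z|=\rho$ as functions of $(\sigma,s)$, where $z=\rho e^{is}$. This pair of circles has total length $4\pi$, and $\|\cdot\|$ is the $L^2$ norm for $ds/2\pi$. Put $\omega=2\pi\sin\theta_0/\kappa$ and
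\[
Y=\omega\,y_\sigma(\rho e^{is}),\qquad N(\tau)=\|\nu e^{\tau Y}\|,\qquad
\mathcal M\nu(k,p)=\sum_\sigma(-1)^{p\sigma}\int\nu\,e^{\tau Y-iks}\,\frac{ds}{2\pi}.
\]

For a curve $\phi$ let $h=(1-q(\phi)-Tq(\phi))/L(\phi,T\phi)$ and $a=-h-T^{-1}h$. Let $a^0(z)=-2+O(z)$ be the value of $a$ for $\varphi$ at $\theta=\theta_0$, $w=0$. To a pair $\nu$ of real polynomials with terms of degrees in $[3,K]$ we associate the variation $n$ of the table defined by
\[
\nu_\sigma=\tfrac12a^0_\sigma\cdot n_\sigma\circ\varphi^0_\sigma ,
\]
with $c$ unchanged. The map $\nu\mapsto j^Kn$ is linear and injective, and it distorts norms by at most $C^K$.

\begin{lemma}\label{resp}
Let $q\in\K_M$ and let $(k,p)$ be a row.
\begin{enumerate}
\item Replacing $q$ by its truncation at order $K$ changes $m_{k,p}$ by a negligible amount.
\item If $\nu$ has no terms of degree below $2\eps K$, then
\[
\rho^k\,dm_{k,p}(q)[j^Kn]=\mathcal M\nu(k,p)+O(K^{-4/5}N(\tau))+\text{negligible}\cdot\|\nu\| .
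\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|I_*|\le CK^{-9/10}$. So a series in $I$ that is bounded by $C^K$ on a fixed disc, and vanishes to order $\eps K/3$, is negligible at $I_*$. The first claim follows, because the coefficients of $I^j$ in $G_k$ and $\Theta$ depend only on $j^{k+2j}q$.

For the second claim take $\|\nu\|=1$. The variation of $\kappa$ is zero, and the variation $\dot\phi$ of $\phi$ is $O_{2\eps K-3}$. So the variation of $\Theta(I_*)$ is negligible.

By \eqref{var}, the variation of $G(\phi)$ equals $a\,n(\phi)+E\dot\phi$ modulo the image of $\nabla$. At $t=0$ this image contains no multiple of $e_+$. Since $E=O_{k-2}$, the term $E\dot\phi$ contributes negligibly. So do the terms of $n$ of order above $K$. Up to a negligible error, the derivative is therefore
\begin{equation}\label{mel}
\Theta(I_*)^{1/2}\,\frac12\sum_\sigma\frac{(-1)^{p\sigma}}{2\pi i}\oint_{|z|=\rho}\big(a_\sigma\,n_\sigma(\phi_\sigma)\big)(z,I_*/z)\,\frac{dz}{z^{k+1}} .
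\end{equation}

Next we compare $\theta_*$ with $\theta_0$. A coefficient of $\phi$ of degree $j$ differs from its first-order Taylor polynomial at $\theta_0$ by at most $C^j\eta^2$. If $\eta\le C^{-1}j^{-\varsigma-1}$, this is Cauchy's estimate. Otherwise it follows from the bounds $C^j$ on the individual terms. The same holds for $T\phi$. The terms of degree above $k-3$ are $O(2^{-k})=O(\eta^2)$ on our discs. Hence for $\rho/2\le|z|\le2\rho$,
\[
\phi(z,I_*/z)=\varphi^0+I_*\varphi^1+O(\eta^2),\qquad a(z,I_*/z)=a^0+O(\eta).
\]

In \eqref{mel} use the variable
\[
\xi=(\varphi^0_\sigma)^{-1}(\phi_\sigma(z,I_*/z))=z\big(1+I_*y_\sigma(z)+O(\eta^2)\big),
\]
and move the contour to $|\xi|=\rho$. Then
\[
\frac{dz}{z^{k+1}}=e^{kI_*y_\sigma(\xi)}\big(1+O(\eta+k\eta^2)\big)\frac{d\xi}{\xi^{k+1}} .
\]
Finally, $kI_*=\omega\tau+O(k\eta^2)$ and $\eta+k\eta^2\le CK^{-4/5}$.
\end{proof}

\section{A lower bound for the response}\label{sec5}

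We only have data at coprime pairs $(k,p)$. The aim of this section is to show that they suffice.

Fix $q^\circ\in\K_M$. As $\rho\to0$, the function $\rho^2\re y_\sigma(\rho e^{is})$ tends to $\cos2s$ in $C^2$. So for $\rho<\rho_0$ it has exactly four critical points, all non-degenerate. Being even in $s$, it has its maxima at $s=0$ and $s=\pi$.

A set $\Sigma$ in the pair of circles is \emph{admissible} if it is invariant under $s\mapsto-s$ and consists of at most one closed arc in each of the eight open intervals where $\re Y$ is monotone.

\begin{lemma}\label{space}
For large $K$ there is a space $V$ of pairs of real polynomials, with terms of degrees in $[2\eps K,(1-2\eps)K]$, such that
\[
\dim V\ge\Big(\frac{|\Sigma|}{2\pi}-12\eps\Big)K,\qquad \|\nu 1_{\Sigma^c}\|\le e^{-\sqrt K}\|\nu\|\quad\text{for }\nu\in V.
\]
\end{lemma}

\begin{proof}
Shrink the arcs symmetrically to get $\Sigma'$ with $|\Sigma\setminus\Sigma'|<\eps$. Consider polynomials with $K_1=\lfloor(1-5\eps)K\rfloor$ consecutive degrees centred at $K/2$. They are parametrized by their values at the nodes $s\in2\pi\Z/K_1$. Take the real ones that vanish at all nodes outside $\Sigma'$.

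Convolve the indicator of an intermediate set with a normalized even power of $\cos(s/2)$. This gives an even trigonometric polynomial $\chi$ of degree at most $\eps K/3$, with $\chi\ge1/2$ on $\Sigma'$ and $|\chi|\le e^{-K/C}$ off $\Sigma$. Let $V$ consist of the products $\nu=\chi f$, with $f$ as above. Evaluating at the nodes gives $\|f\|\le C\max|\nu|\le C\sqrt K\|\nu\|$, and the claim follows.
\end{proof}

Let $Q$ be the product of the odd primes below $1000$. Consider the countably many functions
\begin{equation}\label{reg}
\omega y_\sigma(z)-\omega y_{\sigma'}(e^{i\vartheta}z)-i\pi l/Q,\qquad l\in\Z,\quad\vartheta\in(\pi\Z+\theta_0\Z)/Q .
\end{equation}
We call $\rho$ \emph{regular} for $q^\circ$ if those of them that are not identically zero have no zeros on $|z|=\rho$. All but countably many $\rho$ are regular. If \eqref{reg} vanishes identically, then the coefficient of $z^{-2}$ gives $e^{i\vartheta}=\pm1$, and the constant term gives $l=0$.

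\begin{lemma}\label{obs}
Suppose that $q^\circ$ is not even, $\rho$ is regular and $\Sigma$ is admissible. Then $q^\circ$ has a neighbourhood in $\K_M$ on which the following holds for large $K$. For every non-zero $\nu\in V$, each of the two ranges $H/2\le\pm\tau\le H$ contains a row with
\[
|\mathcal M\nu(k,p)|\ge K^{-2/3}N(\tau).
\]
If neither slope of $q^\circ$ is even, then $k$ can be taken odd.
\end{lemma}

\begin{proof}
We treat positive $\tau$; the other range is identical. In this proof, \emph{tiny} means smaller than any power of $K$. Put $\ell=\log^2K$ and $\lambda=H^{-1/4}$.

\emph{Step 1: concentration near one level.}
The function $\log N$ is convex and has bounded slope. Its second differences with step $\sqrt H$ along $[H/2,H]$ thus have sum $O(\sqrt H)$. So one of them is $O(1)$, say at $\tau_0\in[H/2+\sqrt H,H-\sqrt H]$. Let $t_0$ be the slope of the chord of $\log N$ between $\tau_0\pm\sqrt H$, and let $f=\nu e^{\tau_0Y}/N(\tau_0)$. Then
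\begin{equation}\label{conc}
\|f\|=1,\qquad \|fe^{\sqrt H|\re Y-t_0|}\|\le C .
\end{equation}
Let $f_i$ be the restriction of $f$ to the part of the $i$-th arc of $\Sigma$ where $|\re Y-t_0|\le\lambda$. If this part is not empty, it is an interval of length $O(\lambda)$. Pick a point $(\sigma_i,s_i)$ in it. By \eqref{conc} and Lemma \ref{space}, the norm of $f-\sum f_i$ is tiny, even with the weight $e^{3\ell|\re Y-t_0|}$.

\emph{Step 2: reduction to an exponential sum.}
Let $\hat f_i$ be the Fourier transform of $f_i$ on the real line. Let $B$ be the maximum of $|\hat f_i(k)|$ over all $i$ and all real $k$, attained at $k_0$.

Since $Y$ is analytic, the $j$-th Fourier coefficient of $e^{\tau_0Y}$ is $O(e^{CH-|j|/C})$. Also, $f_i$ differs by a tiny amount from the product of $f$ with a fixed smooth cutoff. Hence $\hat f_i$ is tiny outside $[\frac32\eps K,(1-\frac32\eps)K]$, both in $L^2$ and in $L^\infty$. By Plancherel's theorem, $B\ge C^{-1}K^{-1/2}$ and $k_0$ lies in this interval.

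Let $|k-k_0|\le\ell$ and $|\tau-\tau_0|\le3\ell$. By Cauchy's estimate, the $j$-th Taylor coefficient at $s_i$ of
\[
e^{(\tau-\tau_0)(Y(s)-Y(s_i))-i(k-k_0)(s-s_i)}
\]
is $O(\ell^j)$. By Bernstein's inequality, $|\int(s-s_i)^jf_ie^{-ik_0s}\,ds/2\pi|\le(C\lambda)^jB$. Since $\ell\lambda\to0$, we get
\begin{equation}\label{sum}
\frac{\mathcal M\nu(k,p)}{N(\tau_0)e^{t_0(\tau-\tau_0)}}=\sum_ib_i\chi_i(k,p)+o(B),\qquad\max|b_i|=B,
\end{equation}
with at most eight characters of $\Z^2$,
\[
\chi_i(k,p)=(-1)^{p\sigma_i}\exp\big(-iks_i+i(p-k\theta_0/\pi)\im Y(\sigma_i,s_i)\big).
\]

\emph{Step 3: a grid of coprime pairs.}
Choose even integers $k_1,p_1$ with $k_1\equiv1\bmod Q$, uniformly at random within $\ell/2$ of $k_0$ and of $\tau_0+k_0\theta_0/\pi$ respectively. Consider the $192$ pairs
\[
(k_1+Qa,\ p_1+Qb),\qquad 0\le a,b<16,\quad a,b\text{ not both even}.
\]
None has a common prime factor below $1000$. Fix one pair. It has a common prime factor $\mathfrak p\in[1000,\ell]$ with probability at most
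\[
\sum_{\mathfrak p}(1/\mathfrak p+C/\ell)^2\le2/1000+o(1).
\]
Its first entry has at most $\log K$ prime factors above $\ell$, and each divides the second entry with probability $O(1/\ell)$. Thus for some choice of $k_1,p_1$ all $192$ pairs are coprime. They are rows to which \eqref{sum} applies.

\emph{Step 4: the sum is not small on the grid.}
We claim that $|\sum b_i\chi_i|\ge B/C$ at one of these pairs, provided the neighbourhood of $q^\circ$ is small. If not, pass to a limit. We obtain distinct points $(\sigma_i,s_i)$ on one level of $\re Y$ for the table $q^\circ$, and numbers $b_i'$, not all zero, such that $\sum b_i'\chi_i(a,b)^Q$ vanishes at all $192$ values of $(a,b)$.

A combination of at most eight characters that vanishes on an $8\times8$ block vanishes identically, by Vandermonde's determinant in each variable. Apply this on each of the three parity classes of $(a,b)$. We see that the terms with a common value of $\chi_i^{2Q}$ sum to zero on each of these classes.

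If $\chi_i^{2Q}=\chi_{i'}^{2Q}$, then $\rho e^{is_i}$ is a zero of one of the functions \eqref{reg}. By regularity, $s_{i'}-s_i\in\{0,\pi\}$ and $y_{\sigma_i}(z)\equiv y_{\sigma_{i'}}(\pm z)$, with the corresponding sign. So each group of terms has the form
\[
\chi(a,b)\sum_{e,e'\in\{0,1\}}b_{ee'}(-1)^{ea+e'b}.
\]
Here $e$ records the half-turn, $e'$ records the mirror, and $b_{ee'}=0$ if the corresponding point is absent. Vanishing on three parity classes forces the four numbers $b_{ee'}$ to be equal. If they are not zero, both slopes are even, which is excluded.

The pairs with odd $k$ are those with odd $a$. Vanishing on these alone gives $b_{0e'}=b_{1e'}$. So either the group is zero or one slope is even. This proves the claim in both forms.

Finally, \eqref{conc} gives $N(\tau)\le CN(\tau_0)e^{t_0(\tau-\tau_0)}$. So \eqref{sum} yields a row with $|\mathcal M\nu|\ge C^{-1}K^{-1/2}N(\tau)$.
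\end{proof}

\section{Counting partners}\label{sec6}

We work in either of the two classes of tables.

\begin{proposition}\label{count}
Let $q^\circ\in\K_M$ have $\alpha_0\alpha_1\ne0$.
\begin{enumerate}
\item There is a closed neighbourhood $\mathcal U$ of $q^\circ$ in $\K_M$ such that the tables in $\mathcal U$ with an even partner in $\K_M$ form a thin set.
\item Let $\tilde q^\circ\in\K_M$ be a partner of $q^\circ$ that is not even. Suppose that $\re Y$ and $\re\tilde Y$ have different distributions for some $\rho$ that is regular for both tables. Then there are closed neighbourhoods $\mathcal U,\tilde{\mathcal U}$ of $q^\circ,\tilde q^\circ$ in $\K_M$ such that the tables in $\mathcal U$ with a partner in $\tilde{\mathcal U}$ form a thin set.
\end{enumerate}
\end{proposition}

\begin{proof}
The sets in question are compact, since each coefficient of the normal form is a continuous function of a finite jet. We prove the second claim for the general class first.

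\emph{Choice of subspaces.}
For some $t_1$, the sets $\{\re Y>t_1\}$ and $\{\re\tilde Y>t_1\}$ have different lengths. Assume that the first is longer; the other case is the same with $\tau$ replaced by $-\tau$. Then there are $\zeta>0$ and admissible sets $\Sigma,\tilde\Sigma$ with
\begin{equation}\label{gap}
\re Y>t_1+\zeta\ \text{ on }\Sigma,\qquad\re\tilde Y<t_1-\zeta\ \text{ on }\tilde\Sigma,\qquad|\Sigma|+|\tilde\Sigma|>4\pi .
\end{equation}
Choose $\mathcal U,\tilde{\mathcal U}$ so that \eqref{gap} and Lemma \ref{obs} hold on them. We define them by conditions on finitely many coefficients, so that they are preserved by truncation at high order. Take $\eps$ so small that the spaces of Lemma \ref{space} satisfy
\begin{equation}\label{dim}
\dim V+\dim\tilde V\ge(2+7\eps)K .
\end{equation}

\emph{Two close pairs of partners.}
Suppose that our set $\mathcal A$ is not thin. Put $\delta=\exp(-K\sqrt{\log K})$. Then $C^K=\delta^{-o(1)}$, and negligible quantities are smaller than any power of $\delta$. For arbitrarily large $K$, the volume of $j^K\mathcal A$ is at least $\delta^{o(K)}$.

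Cover the jets of $\K_M$ by $\delta^{-2\eps K+o(K)}$ closed cubes of side $\delta^\eps$. For some two cubes, the jets in the first that come from tables with a partner in the second have volume at least $\delta^{4\eps K+o(K)}$. Here the tables are taken in $\mathcal U$ and the partners in $\tilde{\mathcal U}$. Fix reference tables in $\mathcal U$ and $\tilde{\mathcal U}$, truncated at order $K$, with jets in these two cubes. Use them to define $\mathcal M$, $\tilde{\mathcal M}$ and the maps $\nu\mapsto j^Kn$. These maps embed $V$ and $\tilde V$ in the space of jets.

By Fubini's theorem, some translate of $V$ meets our set of jets in volume at least $\delta^{4\eps K+o(K)}$. This slice contains at least
\[
\delta^{-(1-\eps)\dim V+4\eps K+o(K)}
\]
points that are $\delta^{1-\eps}$-separated. For each point choose a table and a partner as above. Sort these pairs according to two pieces of information:
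\begin{itemize}
\item the signs in Proposition \ref{sign} for all rows, which gives at most $2^{3KH}=\delta^{-o(K)}$ possibilities;
\item the projection of the jet of the partner to $\tilde V^\perp$, to precision $\delta$, which gives at most $\delta^{-(2K-\dim\tilde V)+o(K)}$ possibilities.
\end{itemize}
By \eqref{dim}, two pairs $(q^1,\tilde q^1)$ and $(q^2,\tilde q^2)$ fall into the same class.

The jet of $q^1-q^2$ corresponds to some $\nu\in V$. The jet of $\tilde q^1-\tilde q^2$ is within $\delta^{1-o(1)}$ of the jet corresponding to some $\tilde\nu\in\tilde V$. Moreover,
\[
\Xi:=\max(\|\nu\|,\|\tilde\nu\|)\ge\delta^{1-\eps+o(1)} .
\]

\emph{Comparison of the responses.}
Since the signs agree, for every row
\[
m_{k,p}(q^1)-m_{k,p}(q^2)=\pm\big(m_{k,p}(\tilde q^1)-m_{k,p}(\tilde q^2)\big)+\text{negligible}.
\]
By the first part of Lemma \ref{resp} we may truncate all four tables at order $K$. By Cauchy's estimate, $dm_{k,p}$ has norm at most $C^K$ and varies by at most $C^K\delta^\eps$ on each cube. The second part of Lemma \ref{resp} now gives
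\begin{equation}\label{comp}
\big||\mathcal M\nu(k,p)|-|\tilde{\mathcal M}\tilde\nu(k,p)|\big|\le CK^{-4/5}\big(N(\tau)+\tilde N(\tau)\big)+\delta^{\eps/2}\Xi ,
\end{equation}
where $\tilde N(\tau)=\|\tilde\nu e^{\tau\tilde Y}\|$.

Suppose that $\|\nu\|\ge\|\tilde\nu\|$. For $H/2\le\tau\le H$, Lemma \ref{space} and \eqref{gap} give
\[
\tilde N(\tau)\le Ce^{-\zeta H}N(\tau),\qquad \Xi\le e^{CH}N(\tau).
\]
Also $|\tilde{\mathcal M}\tilde\nu|\le2\tilde N(\tau)$. So \eqref{comp} implies $|\mathcal M\nu|\le CK^{-4/5}N(\tau)$ on all these rows, contrary to Lemma \ref{obs}. If $\|\tilde\nu\|>\|\nu\|$, use the rows with $-H\le\tau\le-H/2$ and exchange the roles of the two tables. This proves the second claim.

\emph{Even partners.}
For the first claim, take any regular $\rho$, any admissible $\Sigma$ of positive length, and a small $\eps$. The same slicing, with no sorting of partners, gives two tables whose jets differ by some $\nu\in V$ with $\|\nu\|\ge\delta^{1-\eps+o(1)}$. By \eqref{even} and Proposition \ref{sign}, both have negligible $m_{k,p}$ for odd $k$. So \eqref{comp} holds on odd rows with $\tilde\nu=0$. As $\alpha_0\alpha_1\ne0$, neither slope of $q^\circ$ is even. This contradicts the last sentence of Lemma \ref{obs}.

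\emph{The symmetric class.}
Here $\varphi_1(z,w)=-\varphi_0(-z,-w)$ and $y_1(z)=y_0(-z)$. Variations within the class correspond to $\nu_1(z)=\nu_0(-z)$. We choose $\Sigma,\tilde\Sigma,V,\tilde V$ with this symmetry. The dimensions of $V$, of $\tilde V$ and of the jet space are all halved to leading order, and the argument is unchanged.
\end{proof}

\section{Recovering the table}\label{sec7}

\subsection{From distributions to slopes}

A non-trivial polynomial equation on a finite jet defines a thin set. By Lemma \ref{tri} we may therefore assume that
\[
\kappa\,\alpha_0\alpha_1(\alpha_0^2-\alpha_1^2)\ne0,
\]
or that $\kappa\alpha_0\ne0$ in the symmetric class. Any such table and any partner of it lie in a common $\K_M$.

The space $\K_M\times\K_M$ is second countable, so countably many of the neighbourhoods in Proposition \ref{count} cover all the cases it describes. Thus, outside a countable union of thin sets, every partner $\tilde q$ of $q$ has the following property: for all but countably many small $\rho$, the functions $\re y$ and $\re\tilde y$ have the same distribution on the pair of circles $|z|=\rho$.

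The density of this distribution is unbounded exactly near the critical values. The positive critical values are the numbers $y_\sigma(\pm\rho)$. By the identity theorem, each of the functions $y_\sigma(\pm z)$ equals one of the functions $\tilde y_\sigma(\pm z)$.

In the symmetric class this gives $\tilde y=y$ after a reflection. Since $c=\tilde c=1$, Lemma \ref{tri} gives $\tilde q=q$. This proves Theorem \ref{th3} for that class.

In the general class the four functions $y_\sigma(\pm z)$ are distinct. After replacing $\tilde q$ by a congruent table we get
\begin{equation}\label{flip}
\tilde y_0(z)=y_0(z),\qquad\tilde y_1(z)=y_1(\iota z),\qquad\iota=\pm1 .
\end{equation}
If $\iota=1$ and $\tilde c=c$, then $\tilde q=q$ by Lemma \ref{tri}. It remains to exclude the other cases.

\subsection{The last two parameters}

\begin{lemma}\label{last}
Outside a proper algebraic set of $6$-jets of $q$, a partner satisfying \eqref{flip} has $\iota=1$ and $\tilde c=c$.
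\end{lemma}

\begin{proof}
Put $b=c^2$, $L=L_0$ and $L_{12}=\partial_1\partial_2L$. We use the function
\[
\mathcal C=L_{12}^{-1}\,\partial_1\partial_2\log(-L_{12}),
\]
which does not change under separate reparametrizations of the two mirrors. We compute it in two ways.

\emph{From the length.}
The coefficient of $x^2x'^2$ in $L$ is $-(1+g(b+b^{-1}))/4$, and $L$ has no mixed cubic terms. Hence
\begin{equation}\label{c0}
\mathcal C(0)=-1-g(b+b^{-1}).
\end{equation}
For an even table, $q_{0,4}$ and $q_{1,4}$ enter the quadratic part of $\mathcal C$ only through the term $\frac12(c_0x-c_1x')^2(q_{0,4}x^4+q_{1,4}x'^4)$ of $L$. So this quadratic part is
\begin{equation}\label{c2}
12\,(b^{-1}q_{0,4}\,x^2+b\,q_{1,4}\,x'^2)+(\text{a form depending only on }b).
\end{equation}

\emph{From the conjugacy.}
Let $U=z+w$ and $U'=e^{i\theta_0}z+e^{-i\theta_0}w$. Then
\[
I=\tfrac e2(U^2+U'^2-2gUU'),\qquad e=1/(2\sin^2\theta_0).
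\]
The conjugacy pulls the invariant form $-L_{12}\,dx\wedge dx'$ back to $dU\wedge dU'$ times a series in $I$. This series is the same for both partners. We rescale $z,w$ to make it equal to $1$. This preserves \eqref{flip} and makes all coefficients polynomial in $b^{\pm1}$ and the $q_{\sigma,j}$.

Let $\xi=\xi_0$, let $\xi'$ be $\xi_1$ composed with the rotation by $\theta(J)$, and let $\mathcal J=\partial(\xi,\xi')/\partial(U,U')$. In the coordinates $\xi,\xi'$ we have $L_{12}=-1/\mathcal J$, so
\[
\mathcal C=\mathcal J\,\partial_\xi\partial_{\xi'}\log\mathcal J .
\]
Now $\xi=U+\alpha_0I+O_3$ and $\xi'=U'+\alpha_1I+O_3$, with cubic terms linear in $\gamma_0,\gamma_1,\theta_1$. Let $f=\alpha_0\partial_UI+\alpha_1\partial_{U'}I$. Apart from terms linear in $\gamma_0,\gamma_1,\theta_1$, the quadratic part of $\log\mathcal J$ in $\xi,\xi'$ is
\[
-\tfrac12f^2-e(\alpha_0^2+\alpha_1^2-2g\alpha_0\alpha_1)I .
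\]
Therefore
\[
\mathcal C(0)=e^2\big(2g(\alpha_0^2+\alpha_1^2)-(1+3g^2)\alpha_0\alpha_1\big)+(\text{a linear form in }\gamma_0,\gamma_1,\theta_1).
\]
Comparing with \eqref{c0} and \eqref{flip}, we obtain
\begin{equation}\label{e1}
g\,(b+b^{-1}-\tilde b-\tilde b^{-1})=(1-\iota)\,e^2(1+3g^2)\,\alpha_0\alpha_1 .
\end{equation}

\emph{Reduction to even tables.}
Work with the complex variables $(j^6q,\tilde b)$. If $\iota=1$, the only unwanted solution of \eqref{e1} is $\tilde b=1/b$; let $\mathcal V$ be this hypersurface. If $\iota=-1$, let $\mathcal V$ be the hypersurface \eqref{e1}. It is irreducible, because $\alpha_0$ and $\alpha_1$ are independent coordinates. In both cases $\mathcal V$ contains all points with $q$ even and $\tilde b=1/b$.

By Lemma \ref{tri}, matching the numbers $u_j^\pm$ according to \eqref{flip} expresses $j^6\tilde q$ as a regular function on $\mathcal V$. A true partner satisfies two further equations,
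\begin{equation}\label{e2}
\tilde\gamma_0=\gamma_0,\qquad\tilde\theta_2=\theta_2 .
\end{equation}
It suffices to show that they do not both hold identically on $\mathcal V$. For then their solution set has smaller dimension than the space of $6$-jets, and its projection lies in a proper algebraic set.

\emph{The even case.}
Suppose that \eqref{e2} holds for all even $q$ with $\tilde b=1/b$. Then $\tilde q$ is even too. The series $\xi_\sigma$ and $\tilde\xi_\sigma$ are odd and symmetric, and they have the same coefficients at $z^j$ and $z^{j-1}w$ for $j\le5$. So for some numbers $\eps_0,\eps_1$,
\[
\tilde\xi-\xi=\eps_0I^2U+O_6,\qquad\tilde\xi'-\xi'=\eps_1I^2U'+O_6 .
\]
Hence the quadratic part of $\tilde{\mathcal C}-\mathcal C$ is a combination of
\[
\partial_U^2\partial_{U'}(I^2U)=6e^2\big(-2gU^2+(1+2g^2)UU'-gU'^2\big)
\]
and the same form with $U$ and $U'$ exchanged. Both forms are annihilated by the functional
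\[
\Pi(p_1U^2+p_2UU'+p_3U'^2)=p_1+p_3+\frac{3g}{1+2g^2}\,p_2 .
\]

On the other hand, $x=U+O_3$ and $x'=U'+O_3$. By Lemma \ref{tri}, $\tilde q_{\sigma,4}-q_{\sigma,4}$ depends only on $b$. So by \eqref{c2}, the value of $\Pi$ on the quadratic part of $\tilde{\mathcal C}-\mathcal C$ is
\[
12\,(b-b^{-1})(q_{0,4}-q_{1,4})+(\text{a function of }b).
\]
This is not identically zero, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{th3}.

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
The $K$-jets of a ball in the space of Theorem \ref{th1} fill a set of volume at least $e^{-CK^2}$. So thin sets are closed and have empty interior in that space. For the random table, the law of $j^Kq$ has density at most $e^{CK^2}$, so thin sets have probability zero. Now apply Theorem \ref{th3}, in either class.

For the last sentence of Theorem \ref{th2}, a convergent even part would give a centrally symmetric partner. This partner is the table itself or its reflection, and the reflection changes the sign of the odd part.
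\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The domains form a locally closed subset of a Banach space, hence a Baire space. The coefficients of the table are continuous on it. We check that the $K$-jets of any non-empty open set contain a cube of side $C^{-K}$.

Near a given table, the germs of the support function at the two vertical directions depend holomorphically on the mirrors. The $K$-jets of these germs and of the mirrors determine each other. By Cauchy's estimate, a change of size $\delta\le C^{-K}$ in $j^Kq$ thus requires a change of size at most $C^K\delta$ in the two jets of the support function.

Let $t$ be the normal angle measured from the vertical. Any such change is realized by a trigonometric polynomial $P_1(\sin t)+\cos t\,P_2(\sin t)$ with $\deg P_i\le K$. To find it, use $\sin t$ as a coordinate at $t=0$ and $t=\pi$, and take the half-sum and half-difference of the two jets. Its norm in the strip is at most $C^K\delta$, with a larger $C$.

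So thin sets are nowhere dense in this space, and a generic domain has a determined table. Two connected closed analytic curves that share an arc coincide, which proves the corollary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{cms} C. Carminati, S. Marmi, D. Sauzin, \emph{There is only one KAM curve}, Nonlinearity 27 (2014).

\bibitem{cdv} Y. Colin de Verdi\`ere, \emph{Sur les longueurs des trajectoires p\'eriodiques d'un billard}, S\'eminaire de Th\'eorie spectrale et g\'eom\'etrie 1 (1982--1983), exp. 3.

\bibitem{dkl} J. De Simoi, V. Kaloshin, M. Leguil, \emph{Marked length spectral determination of analytic chaotic billiards with axial symmetries}, Invent. Math. 233 (2023).

\bibitem{dkw} J. De Simoi, V. Kaloshin, Q. Wei, \emph{Dynamical spectral rigidity among $\Z_2$-symmetric strictly convex domains close to a circle}, Ann. of Math. 186 (2017).

\bibitem{fkt} C. Fierobe, V. Kaloshin, F. Trujillo, \emph{Rigidity of Mather's $\beta$-function on a KAM set for analytic billiards-like maps and unique quasi-analytic continuation}, arXiv:2608.15401.

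\bibitem{helfter} M. Helfter, \emph{Jet rigidity of Mather's $\beta$-function and complexified KAM curves holomorphic in potential for analytic standard maps}, arXiv:2609.15617.

\bibitem{hz} H. Hezari, S. Zelditch, \emph{Centrally symmetric analytic plane domains are spectrally determined in this class}, arXiv:2104.08534.

\bibitem{kt} A. N. Kolmogorov, V. M. Tikhomirov, \emph{$\eps$-entropy and $\eps$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).

\bibitem{koval} I. Koval, \emph{Billiard tables with analytic Birkhoff normal form are generically Gevrey divergent}, arXiv:2403.14448.

\bibitem{krik} R. Krikorian, \emph{On the divergence of Birkhoff normal forms}, Publ. Math. IH\'ES 135 (2022).

\bibitem{lm} M. Levi, J. Moser, \emph{A Lagrangian proof of the invariant curve theorem for twist mappings}, Proc. Sympos. Pure Math. 69 (2001).

\bibitem{ms} S. Marmi, D. Sauzin, \emph{Quasianalytic monogenic solutions of a cohomological equation}, Mem. Amer. Math. Soc. 164 (2003).

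\bibitem{perez} R. P\'erez-Marco, \emph{Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. 157 (2003).

\bibitem{russ} H. R\"ussmann, \emph{Invariant tori in non-degenerate nearly integrable Hamiltonian systems}, Regul. Chaotic Dyn. 6 (2001).

\bibitem{siburg} K. F. Siburg, \emph{The principle of least action in geometry and dynamics}, Lecture Notes in Math. 1844, Springer, 2004.

\bibitem{tresh} D. Treschev, \emph{Billiard map and rigid rotation}, Physica D 255 (2013).

\bibitem{wz} Q. Wang, K. Zhang, \emph{Gevrey regularity for the formally linearizable billiard of Treschev}, arXiv:2211.03182.

\bibitem{zres} S. Zelditch, \emph{The inverse resonance problem for $\Z_2$-symmetric analytic obstacles in the plane}, arXiv:math/0202075.

\bibitem{z} S. Zelditch, \emph{Inverse spectral problem for analytic domains, II: $\Z_2$-symmetric domains}, Ann. of Math. 170 (2009).

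\end{thebibliography}

\end{document}
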